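\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DM}{\mathcal{D}_M}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Generic convergence to a single aggregate in subcritical\\ quasilinear Keller-Segel systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the large time behavior of the Neumann problem for
\[
 \left\{\begin{array}{l}
 u_t=\nabla\cdot(D(u)\nabla u)-\nabla\cdot(S(u)\nabla v),\\[1mm]
 v_t=\Delta v-v+u,
 \end{array}\right.
\]
in an arbitrary smooth bounded domain $\Omega\subset\R^n$, $n\ge2$. The ratio $S(u)/D(u)$ is analytic and asymptotic to $Ku^\alpha$. For $\alpha<\frac2n$ all solutions are known to be bounded.

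\noindent We prove that if $0<\alpha<\frac2n$ and the mass is large, then almost every solution converges to a steady state consisting of exactly one aggregate. This aggregate has a universal profile and is attached to the boundary. Its position is selected by the mean curvature if $n\ge3$, and by the Robin function if $n=2$. When the respective function is Morse, the stable steady states correspond bijectively to its local maxima, and together they attract an open dense set of initial data at an exponential rate. No symmetry and no closeness to a steady state is assumed.

\noindent We also show that if $\alpha>\frac2n$, then in every domain almost every solution of large mass is unbounded.
\end{abstract}

\section*{Introduction}

The subject of this paper is the chemotaxis problem
\begin{equation}\label{0}
 \left\{\begin{array}{ll}
 u_t=\nabla\cdot(D(u)\nabla u)-\nabla\cdot(S(u)\nabla v),\qquad & x\in\Omega,\ t>0,\\[1mm]
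 v_t=\Delta v-v+u, & x\in\Omega,\ t>0,\\[1mm]
 \partial_\nu u=\partial_\nu v=0, & x\in\pO,\ t>0,\\[1mm]
 u(\cdot,0)=u_0,\quad v(\cdot,0)=v_0, & x\in\Omega,
 \end{array}\right.
\end{equation}
in a bounded domain $\Omega\subset\R^n$, $n\ge 2$, with smooth boundary. Here $u$ is the density of cells which climb the gradient of a signal $v$ of their own making. Keller and Segel \cite{KS} introduced such systems to explain how a dispersed population gathers into aggregates. Density-dependent coefficients account for crowding \cite{PH}.

Aggregation has mostly been studied through its extreme form, blow-up, and here the growth of $S/D$ is decisive. For algebraically bounded $D$ and $1/D$, Tao and Winkler \cite{TW} proved that all solutions are bounded if $S/D\le K(u+1)^\alpha$ with $\alpha<\frac2n$. Their assumption that $\Omega$ be convex was removed in \cite{ISY}. If $S/D$ grows with an exponent $\alpha>\frac2n$, then there are unbounded radial solutions in balls \cite{Win}, and under further conditions these blow up in finite time \cite{CS,CF}.

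Boundedness does not tell whether cells aggregate. Solutions of small mass may become homogeneous (see e.g.\ \cite{CW}), but for $\alpha>0$ the constant state is unstable at large mass. Convergence to \emph{some} steady state is known for several versions of \eqref{0} \cite{FLP,Jiang}, without identification of the limit. Simulations and asymptotic analysis, mainly in one dimension, suggest a definite scenario: several peaks emerge, merge or dissolve, and a single one survives at the boundary \cite{PH,PoH,DS,KKW}. Our purpose is to prove that this final state is the generic one at large mass, in every dimension $n\ge2$, in every domain, and for all $\alpha\in(0,\frac2n)$.

Throughout we assume that
\begin{equation}\label{reg}
 D,S\in C^\infty([0,\infty)),\quad S(0)=0<S'(0),\quad S/D \text{ is positive and real analytic on }(0,\infty),
\end{equation}
that, as in \cite{TW},
\begin{equation}\label{D}
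 K_0(u+1)^{m_0-1}\le D(u)\le K_1(u+1)^{m_1-1}\qquad\text{for all }u\ge0
\end{equation}
with $K_0,K_1>0$ and $m_0,m_1\in\R$, and that for some $K>0$ and $\alpha>0$,
\begin{equation}\label{alpha}
 \frac{S(u)}{D(u)}=(K+o(1))\,u^\alpha\qquad\text{as }u\to\infty .
\end{equation}
The prototype is $D=(u+1)^{m-1}$, $S=u(u+1)^{q-1}$, with $\alpha=q-m+1$.

Let $X$ be the closure in $(C^{2+1/2}(\bar\Omega))^2$ of the smooth pairs with vanishing normal derivatives, and put
\[
 X_0:=\Big\{(\varphi,\psi)\in X:\io\varphi=0\Big\},\qquad
 \DM:=\Big\{(u_0,v_0)\in X:\ u_0,v_0>0\text{ in }\bar\Omega,\ \io u_0=M\Big\}.
\]
Thus $\DM$ is open in a translate of $X_0$. We call a subset \emph{thin} if it is covered by countably many Lipschitz hypersurfaces, that is, graphs of Lipschitz functions over closed hyperplanes. Thin sets are meagre, and they are null for every nondegenerate Gaussian measure \cite[Chapter 6]{BeL}. A positive steady state $(u,v)$ is called \emph{stable} if
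\begin{equation}\label{Q}
 Q(\psi):=\io(|\nabla\psi|^2+\psi^2)-\min_{c\in\R}\io V(\psi-c)^2\ \ge 0\quad\text{for all }\psi\in H^1(\Omega),\qquad V:=\frac{S(u)}{D(u)},
\end{equation}
and \emph{strictly stable} if $Q(\psi)>0$ for $\psi\neq0$. This is linear stability at fixed mass (Lemma \ref{lem_lin}).

For $\alpha<\frac2n$ we set
\[
 p:=\frac1{1-\alpha},\qquad f_0(w):=\big(K(1-\alpha)w_+\big)^p,\qquad \eps:=M^{-\frac{\alpha}{2-n\alpha}} .
\]
Let $W$ be the radial solution of $-\Delta W=f_0(W)$ in $\R^n$ with $\int_{\R^n}f_0(W)=2$. The function $U:=f_0(W)$ is supported in a ball, whose radius we call $R_*$. Finally we define $\Lambda:\pO\to\R$ as follows. If $n\ge3$, then $\Lambda$ is the mean curvature, taken as the sum of the principal curvatures and positive for balls. If $n=2$, then $\Lambda$ is the Robin function
\[
 \Lambda(\xi):=\lim_{x\to\xi}\Big(G(x,\xi)-\frac1\pi\ln\frac1{|x-\xi|}\Big),
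\]
where $G$ is the Neumann Green function of $-\Delta+1$. We write
\[
 \mathcal K:=\{\xi\in\pO:\ \nabla\Lambda(\xi)=0,\ \nabla^2\Lambda(\xi)\le0\}.
\]
Our first result describes the fate of almost every solution.

\begin{theo}\label{theo1}
Assume \eqref{reg}--\eqref{alpha} with $0<\alpha<\frac2n$. There is $c>0$, and for each $\eta>0$ there is $M_0>0$, such that the following holds for $M\ge M_0$. For all $(u_0,v_0)\in\DM$ outside a thin set, the solution of \eqref{0} converges in $C^2(\bar\Omega)$ to a stable steady state. For every stable steady state $(u_\infty,v_\infty)$ of mass $M$ there is $\xi\in\pO$ with $\dist(\xi,\mathcal K)\le\eta$ such that
\begin{equation}\label{spike}
 \sup_{x\in\Omega}\Big|\eps^{\frac2\alpha}u_\infty(x)-U\Big(\frac{x-\xi}\eps\Big)\Big|\le\eta
 \qquad\text{and}\qquad
 u_\infty\le \exp\big(-c\,\eps^{2-\frac2\alpha}\big)\ \text{ in }\Omega\setminus B_{2R_*\eps}(\xi).
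\end{equation}
\end{theo}

So all but an exponentially small part of the population ends up in one cluster, of diameter of order $\eps$ and height of order $M^{2/(2-n\alpha)}$. Under a nondegeneracy condition we can list the possible limits exactly.

\begin{theo}\label{theo2}
Assume \eqref{reg}--\eqref{alpha} with $0<\alpha<\frac2n$.
\begin{itemize}
\item[i)] Suppose that $\nabla^2\Lambda$ is negative definite on $\mathcal K$, as is the case if $\Lambda$ is a Morse function. Then $\mathcal K=\{\xi_1,\dots,\xi_N\}$ is the set of local maxima of $\Lambda$. For all large $M$ there are exactly $N$ stable steady states of mass $M$, and the $l$-th of them concentrates at $\xi_l$ as $M\to\infty$. Each is exponentially asymptotically stable in $\DM$. The union of their basins of attraction is open and dense in $\DM$, and its complement is thin.
\item[ii)] If $\Omega$ is a ball and $M$ is large, then up to rotations there is exactly one stable steady state of mass $M$.
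\end{itemize}
\end{theo}

In a ball, therefore, all radial solutions of large mass are exceptional. The same method shows that the exponent $\frac2n$ of \cite{TW} separates the generic behaviors in every domain.

\begin{theo}\label{theo3}
Assume \eqref{reg}--\eqref{alpha} with $\alpha>\frac2n$. Then for all large $M$, the set of data in $\DM$ whose solution is bounded is thin.
\end{theo}

We make no claim about $\alpha=\frac2n$ or about the shape of the limits at intermediate masses. Our thresholds for $M$ in Theorems \ref{theo1} and \ref{theo2} come from compactness arguments and are not explicit.

Some further earlier work is closely related. In one dimension, the stability of monotone and non-monotone steady states has been analyzed in \cite{Schaaf,CHWWZ}. In higher dimensions, Ni and Takagi \cite{NT} discovered that least energy solutions of $\eps^2\Delta v-v+v^p=0$ concentrate where the mean curvature is largest. Spikes at its nondegenerate critical points were constructed in \cite{Wei}. For the classical planar model, concentrating steady states governed by the Green function were constructed in \cite{dPW}. These results concern particular steady states, whereas a statement on arbitrary initial data requires a classification of all stable ones, with no a priori information on their energy. For the parabolic-elliptic system with porous medium diffusion in $\R^2$, convergence to a single aggregate was proved in \cite{CHVY} by symmetrization, which is not available in a general domain. For variants of the classical planar model in the disk, generic singularity formation was recently established by Choi and Seo \cite{ChS}.

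The proof has three steps. In Section \ref{s1} we show that almost every bounded solution converges to a stable steady state. This combines classical ideas of Simon \cite{Simon} and Henry \cite{Henry} with a backward uniqueness argument adapted to the cross-diffusion. In Sections \ref{s2} and \ref{s3} we prove that stability alone forces a single boundary aggregate. The use of the Morse index to obtain bounds goes back to \cite{BaL}, and our test function is of the type used in \cite{Farina}. Interior aggregates are excluded by a direct comparison with the whole space. In Section \ref{s4} we carry out a Lyapunov-Schmidt reduction and compute two derivatives of the reduced energy. In contrast to \cite{NT,Wei}, the signal decays only algebraically away from the aggregate. This is why the cases $n=2$, $n=3$ and $n\ge4$ behave differently.

\section{Convergence and stability}\label{s1}

In this section $\alpha>0$ and $M>0$ are arbitrary. We first collect known facts.

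\begin{lem}\label{lem_exist}
Each datum in $\DM$ generates a unique maximal classical solution of \eqref{0}. It stays in $\DM$, is continuous with values in $X$, and is smooth for $t>0$. The time-one map $\Phi$ is $C^1$ on its open domain of definition, and its derivative is the solution operator of the Neumann problem for
\begin{equation}\label{lin}
 \varphi_t=\Delta(D(u)\varphi)-\nabla\cdot\big(S'(u)\varphi\nabla v+S(u)\nabla\psi\big),\qquad \psi_t=\Delta\psi-\psi+\varphi .
\end{equation}
If $u$ is bounded, then the solution is global, and for $t\ge1$ it is bounded in every $C^k(\bar\Omega)$ and bounded away from zero. If $\alpha<\frac2n$, then every solution is bounded.
\end{lem}

\begin{proof}
The system is triangular, so local existence and differentiable dependence follow from Schauder theory and the implicit function theorem; see \cite{Amann,Lunardi}. If $u$ is bounded, then so is $\nabla v$. Hence $u$ solves a uniformly parabolic equation in divergence form with the bounded drift $\frac{S(u)}u\nabla v$. H\"older and Schauder estimates give the $C^k$ bounds, and the Harnack inequality together with $\io u=M$ gives the lower bound. The last assertion is the main result of \cite{TW}, as extended to nonconvex domains in \cite{ISY}.
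\end{proof}

Let $h(u):=\int_1^u D/S$ and $\hat h(u):=\int_1^uh$. The energy
$\F:=\io\big(\hat h(u)-uv+\frac12|\nabla v|^2+\frac12v^2\big)$ satisfies
\begin{equation}\label{energy}
 -\frac{d}{dt}\F=\mathcal E:=\io S(u)|\nabla(h(u)-v)|^2+\io v_t^2 .
\end{equation}
In particular, the positive steady states are the solutions of
\begin{equation}\label{steady}
 h(u)=v-\lambda\ \text{ for some }\lambda\in\R,\qquad -\Delta v+v=u,\qquad \partial_\nu v=0 .
\end{equation}
Analyticity is used only in the next lemma.

\begin{lem}\label{lem_conv}
Every bounded solution converges in $X$ to a positive steady state.
\end{lem}

\begin{proof}
We follow \cite{Simon}. By Lemma \ref{lem_exist} and \eqref{energy}, the orbit is precompact and accumulates at a positive steady state $(u_*,v_*)$, whose energy we call $\F_*$. Write $(u,v)=(u_*,v_*)+z$, and let
\[
 \mathcal G(z):=\Big(h(u)-v-\frac1{|\Omega|}\io(h(u)-v),\ -\Delta v+v-u\Big)
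\]
be the $L^2$ gradient of $\F$ at fixed mass. Let the subscripts $0$ and $N$ indicate zero mean and the Neumann condition. Near $z=0$ the map $\mathcal G$ is analytic from $C^{1/2}_0\times C_N^{2+1/2}$ to $C^{1/2}_0\times C^{1/2}$. The operator $\mathcal G'(0)$ is symmetric. It is Fredholm of index zero both between these spaces and from $L^2_0\times H^2_N$ to $L^2_0\times L^2$, with the same kernel. Let $\Pi$ be the $L^2$ projection onto this kernel. Then $\mathcal G+\Pi$ has an analytic local inverse $\Theta$, and on a small H\"older ball it is bi-Lipschitz for the two weaker norms.

For $\hat z:=\Theta(\Pi z)$ we thus have $\|z-\hat z\|_{L^2\times H^2}\le C\|\mathcal G(z)\|_{L^2}$. It follows that $\|\mathcal G(\hat z)\|_{L^2}\le C\|\mathcal G(z)\|_{L^2}$ and $|\F(z)-\F(\hat z)|\le C\|\mathcal G(z)\|_{L^2}^2$. The finite-dimensional {\L}ojasiewicz inequality for $\F\circ\Theta$ on the kernel now yields $\theta\in(0,\frac12]$ such that
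\[
 |\F-\F_*|^{1-\theta}\le C\|\mathcal G(z)\|_{L^2}\le C\mathcal E^{1/2}
\]
near $(u_*,v_*)$. As long as the solution stays there,
\[
 \|u_t\|_{(H^1)^*}+\|v_t\|_{L^2}\le C\mathcal E^{1/2}\le-C\frac d{dt}(\F-\F_*)^\theta .
\]
On the compact closure of the orbit, the norm of $(H^1)^*\times L^2$ induces the topology of $X$. Hence the solution eventually remains in this neighborhood and converges.
\end{proof}

We next relate \eqref{Q} to the dynamics.

\begin{lem}\label{lem_lin}
At a positive steady state, $\Phi'$ is compact on $X_0$. If the steady state is not stable, then $\Phi'$ has an eigenvalue larger than $1$. If it is strictly stable, then it is exponentially asymptotically stable in $\DM$.
\end{lem}

\begin{proof}
Compactness follows from parabolic smoothing. At a steady state the first equation in \eqref{lin} reads $\varphi_t=\nabla\cdot(S(u)\nabla(\varphi/V-\psi))$. So \eqref{lin} is generated by the self-adjoint operator with compact resolvent associated with the form $-\mathcal B$, where
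\begin{equation}\label{B}
 \mathcal B(\varphi,\psi):=\io\Big(\frac{\varphi^2}V-2\varphi\psi+|\nabla\psi|^2+\psi^2\Big),\qquad\io\varphi=0 .
\end{equation}
Here $\psi$ is measured in $L^2$, and $\varphi$ in the norm dual to $(\io S(u)|\nabla\cdot|^2)^{1/2}$. If $c$ is the minimizer in \eqref{Q}, then $\io V(\psi-c)=0$ and
\[
 \mathcal B(\varphi,\psi)=Q(\psi)+\io\frac{(\varphi-V(\psi-c))^2}V .
\]
Hence the top eigenvalue of the generator is positive in the first case and negative in the second. The eigenfunctions are smooth and belong to $X_0$, and the claims follow.
\end{proof}

To transport instability back to the initial time we need the following.

\begin{lem}\label{lem_dense}
At every point of the domain of $\Phi$, the operator $\Phi':X_0\to X_0$ has dense range.
\end{lem}

\begin{proof}
Let $T(t,s)$ be the evolution operator of \eqref{lin}, and let $0<s<1$. We claim that $T(s,0)X_0$ is dense in $L^2_0\times L^2$. Take an element orthogonal to it as the terminal value at time $s$ in the adjoint Neumann problem
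\[
 -y_t=D(u)\Delta y+S'(u)\nabla v\cdot\nabla y+z,\qquad -z_t=\Delta z-z-\nabla\cdot(S(u)\nabla y).
\]
Then $z(0)=0$ and $y(0)$ is constant. Since $(1,0)$ solves the adjoint problem, we may subtract this constant and assume that $Z:=(y,z)$ vanishes at $t=0$.

The diffusion matrix is not symmetric, but the coupling becomes a lower order term in the space $H^1\times L^2$, whose norm we denote by $\|\cdot\|$. With $\tau=s-t$ we have $Z_\tau+AZ=R$, where $AZ:=(D(u)(y-\Delta y),\,z-\Delta z)$. The operator $A$ is symmetric in $H^1\times L^2$, with form
\[
 a(\tau;Z)=\io\big(D(u)|y-\Delta y|^2+|\nabla z|^2+z^2\big).
\]
Since $u_t$ and the $C^2$ norms of $u$ and $v$ are bounded up to $t=0$, we have $|\partial_\tau a|\le Ca$ and $\|R\|^2\le Ca$. We can therefore use logarithmic convexity (cf.\ \cite{LM}). Wherever $Z\ne0$, the quotient $\mathcal N:=a/\|Z\|^2$ satisfies
\[
 \|Z\|^2\mathcal N'=\partial_\tau a-2\|(A-\mathcal N)Z\|^2+2\langle(A-\mathcal N)Z,R\rangle\le C\|Z\|^2\mathcal N ,
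\]
and $(\ln\|Z\|^2)'\ge-C(1+\mathcal N)$. So a nonzero $Z$ cannot vanish at a later $\tau$. Hence $Z\equiv0$, which proves the claim.

By smoothing, $T(1,s)$ maps $L^2_0\times L^2$ continuously into $X_0$. The closure of the range of $\Phi'=T(1,0)$ thus contains $T(1,s)e$ for every smooth $e\in X_0$. By Schauder estimates $T(1,s)e\to e$ in $X$ as $s\nearrow1$.
\end{proof}

Combining Lemmas \ref{lem_conv}--\ref{lem_dense} with Lemma \ref{lem_app} from the appendix, we arrive at the goal of this section.

\begin{lem}\label{lem_generic}
The set of data in $\DM$ whose solution is bounded but does not converge to a stable steady state is thin.
\end{lem}

\section{The limit profile}\label{s2}

In this section $0<\alpha<\frac2n$, so that $p>1$ and $(n-2)p<n$. The equation $-\Delta w=f_0(w)$ is familiar from the plasma problem, and most of what follows is known in that context \cite{FW,DY}. Its radial solutions with $w(0)>0$ are Lane-Emden functions up to their first zero and harmonic beyond it. They are strictly decreasing and form a single family $w_\sigma(y)=\sigma^{2/\alpha-2}w(\sigma y)$, along which $\int f_0(w_\sigma)$ is proportional to $\sigma^{2/\alpha-n}$. Hence $W$ is well defined. We have $W(\infty)\in(-\infty,0)$ if $n\ge3$, and $W(\infty)=-\infty$ if $n=2$.

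\begin{lem}\label{lem_class}
Let $w\in C^2(\R^n)$ be bounded above and solve $-\Delta w=f_0(w)\not\equiv0$, and suppose that $\int_{|y|>R}f_0(w)\le CR^{n-2/\alpha}$ for large $R$. Then $w$ is radial about some point.
\end{lem}

\begin{proof}
By Liouville's theorem, $w$ is the Newtonian potential of $f_0(w)$ plus a constant $c$. If $n=2$, this potential tends to $-\infty$ at infinity. If $n\ge3$, it tends to $0$ and is at least a positive multiple of $(1+|y|)^{2-n}$. Since $(n-2)p<n$, integrability of $f_0(w)$ then forces $c<0$. In both cases $f_0(w)$ has compact support. Thus it is a stationary state of the aggregation-diffusion equation with Newtonian attraction and diffusion exponent $1+\frac1p$. Such states are radial up to translation \cite[Theorem 2.2]{CHVY}.
\end{proof}

Subcriticality is exactly what makes $W$ stable under the mass constraint.

\begin{lem}\label{lem_nondeg}
Let $V_0:=f_0'(W)$. For all $\psi\in H^1_{loc}(\R^n)$ with $\nabla\psi\in L^2(\R^n)$ we have
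\[
 \int_{\R^n}|\nabla\psi|^2\ge\min_{c\in\R}\int_{\R^n}V_0(\psi-c)^2,
\]
with equality only if $\psi\in\operatorname{span}\{1,\partial_1W,\dots,\partial_nW\}$.
\end{lem}

\begin{proof}
Expand $\psi$ in spherical harmonics. The constant $c$ affects only the radial mode. In the modes of degree one, $-W'$ is a positive solution of the linearized equation. The ground state representation
\[
 \int_0^\infty\Big(\eta'^2+\frac{n-1}{r^2}\eta^2-V_0\eta^2\Big)r^{n-1}dr\ge\int_0^\infty W'^2\Big|\Big(\frac\eta{W'}\Big)'\Big|^2r^{n-1}dr
\]
settles these modes, and gives strict inequality for all higher ones.

For radial $\psi$, the supremum $\sigma$ of the quotient of the right and left sides is attained, because $V_0$ has compact support. After subtracting a constant, a maximizer solves $-\sigma\Delta\psi=V_0\psi$ with $\psi'(R_*)=0$, and we may assume $\psi(0)>0$. Let $r_1\le R_*$ be the first positive zero of $m:=-r^{n-1}\psi'$. Then $\psi$ decreases on $(0,r_1)$ and $\int_{B_{r_1}}V_0\psi=0$, so $\psi(r_1)<0$.

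The scaling mode $Z:=rW'+(\frac2\alpha-2)W$ solves $-\Delta Z=V_0Z$, and
\[
 m_Z:=-r^{n-1}Z'=r^nU+\Big(\frac2\alpha-n\Big)\int_0^r\rho^{n-1}U\,d\rho>0 .
\]
Integrating the identity $(\sigma mZ-m_Z\psi)'=(1-\sigma)r^{1-n}m\,m_Z$ over $(0,r_1)$ gives
\[
 (1-\sigma)\int_0^{r_1}r^{1-n}m\,m_Z\,dr=-m_Z(r_1)\psi(r_1)>0 .
\]
Hence $\sigma<1$.
\end{proof}

\section{Concentration of stable steady states}\label{s3}

Let $(u,v)$ be a positive steady state. Balls will have centers in $\bar\Omega$ and are tacitly intersected with $\bar\Omega$. We call a ball \emph{unstable} if some $\psi\in H^1(\Omega)$ vanishing outside it satisfies $\io(|\nabla\psi|^2+\psi^2)<\io V\psi^2$. A stable steady state has no two disjoint unstable balls. Indeed, a nontrivial combination of the two functions would satisfy $\io V\psi=0$ and hence $Q(\psi)<0$.

If $\alpha<1$, then $h$ maps $(0,\infty)$ onto $\R$. We write $f:=h^{-1}$, so that $u=f(v-\lambda)$ and $V=f'(v-\lambda)$. With $p$ and $f_0$ defined as in the introduction, \eqref{reg} and \eqref{alpha} give
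\begin{equation}\label{f}
 \frac{f(z)}{f_0(z)}\to1,\quad\frac{f'(z)}{f_0'(z)}\to1\quad\text{as }z\to\infty,\qquad cf(z)\le f'(z)\le Cf(z)\le Ce^{cz}\quad\text{for }z\le0 .
\end{equation}
The following estimate is the source of both sides of the dichotomy.

\begin{lem}\label{lem_mass}
Let $\alpha>0$. There is $C>0$, independent of the steady state, with the following properties.
\begin{itemize}
\item[i)] If $\rho\le\operatorname{diam}\Omega$ and $B_{2\rho}(x)$ is not unstable, then $\int_{B_\rho(x)}u\le C\rho^{n-2/\alpha}$.
\item[ii)] If $(u,v)$ is stable and $B_{\rho_0}(x_0)$ is unstable, then $\int_{B_{2\rho}(x_0)\setminus B_\rho(x_0)}u\le C\rho^{n-2/\alpha}$ for all $\rho\ge2\rho_0$.
\end{itemize}
\end{lem}

\begin{proof}
i) Let $\eta$ be a standard cut-off between $B_\rho(x)$ and $B_{2\rho}(x)$. If $\alpha\ge1$, the choice $\psi=\eta$ gives $\int_{B_\rho}u^\alpha\le C\rho^{n-2}$, and H\"older's inequality concludes.

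If $\alpha<1$, let $z:=v-\lambda$, $\beta:=\frac{p+1}{p-1}$ and $\psi:=z_+\eta^\beta$. Since $v>0$, we have $-\Delta z\le f(z)$. Therefore
\[
 \io f'(z)z_+^2\eta^{2\beta}\le\io(|\nabla\psi|^2+\psi^2)\le\io\big(f(z)z_++z_+^2\big)\eta^{2\beta}+\frac C{\rho^2}\io z_+^2\eta^{2\beta-2}.
\]
As $p>1$, \eqref{f} shows that $f'(z)z^2-f(z)z-z^2\ge cz^{p+1}-C$ for $z\ge0$. Young's inequality then yields $\int_{B_\rho}z_+^{p+1}\le C\rho^{n-2\beta}$. The claim follows from H\"older's inequality, since $u\le C(1+z_+^p)$ and $\frac{2\beta p}{p+1}=\frac2\alpha$.

ii) Cover the annulus by a bounded number of balls of radius $\rho/4$ centered in it. Their doubles are disjoint from $B_{\rho_0}(x_0)$, so i) applies to each of them.
\end{proof}

\begin{lem}\label{lem_super}
If $\alpha>\frac2n$, then the masses of the stable steady states are bounded.
\end{lem}

\begin{proof}
If no ball of radius less than $\operatorname{diam}\Omega$ is unstable, use Lemma \ref{lem_mass} i). Otherwise choose an unstable ball $B_{\rho_0}(x_0)$ such that no ball of radius $\rho_0/2$ is unstable. This is possible because $V$ is bounded, so that very small balls are not unstable. Part i) bounds the mass in $B_{2\rho_0}(x_0)$. The bounds from part ii) are summable over dyadic annuli, since $n-\frac2\alpha>0$.
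\end{proof}

From now on until the end of Section \ref{s4} we assume $0<\alpha<\frac2n$. Given $x_0\in\bar\Omega$ we rescale by
\begin{equation}\label{scale}
 x=x_0+\eps y,\qquad\tilde u=\eps^{\frac2\alpha}u,\qquad\tilde v=\eps^{\frac2\alpha-2}v,\qquad w=\eps^{\frac2\alpha-2}(v-\lambda).
\end{equation}
Since $M=\eps^{n-2/\alpha}$, in $\Omega_\eps:=(\Omega-x_0)/\eps$ the problem \eqref{steady} becomes
\begin{equation}\label{scaled}
 -\Delta\tilde v+\eps^2\tilde v=\tilde u=f_\eps(w),\qquad\int_{\Omega_\eps}\tilde u=1,\qquad f_\eps(w):=\eps^{\frac2\alpha}f\big(\eps^{2-\frac2\alpha}w\big).
\end{equation}
Let $F_\eps(w):=\int_{-\infty}^wf_\eps$, also for $\eps=0$. By \eqref{f}, $F_\eps\to F_0$ in $C^2_{loc}(\R)$, and
\[
 0<f_\eps\le C(1+w_+)^p,\qquad0<f_\eps'\le C(1+w_+)^{p-1}.
\]
We call a quantity \emph{negligible} if it is $O(\eps^N)$ for every $N$. For each $c>0$, the functions $F_\eps$, $f_\eps$ and $f_\eps'$ are negligible on $(-\infty,-c]$.

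\begin{lem}\label{lem_one}
Consider stable steady states with $M_k\to\infty$, rescaled about maximum points $x_k$ of $u_k$. Then
\begin{equation}\label{tail}
 \tilde u_k\le C\qquad\text{and}\qquad\int_{|y|>R}\tilde u_k\le CR^{n-\frac2\alpha}\quad\text{for all }R\ge1 .
\end{equation}
Along a subsequence, $w_k-w\to0$ uniformly on bounded sets, where $w$ is a nonconstant solution of $-\Delta w=f_0(w)$ which is radial about $0$. Moreover, either $\dist(x_k,\pO)/\eps_k\to\infty$, or this quotient tends to $0$ and $w=W$.
\end{lem}

\begin{proof}
Define $\delta=\delta_k$ by $\delta^{-2/\alpha}=\max u_k\ge M_k/|\Omega|$, so that $\delta\to0$. We first use \eqref{scale} with $\delta$ in place of $\eps$. Since $0<v_k\le\max u_k$, we then have $|\Delta w_k|\le1$ and $w_k\le w_k(0)\to\frac1{K(1-\alpha)}$. The Harnack inequality for $w_k(0)-w_k$ and elliptic estimates show that $(w_k)$ is locally bounded in $C^{1+1/2}$, up to the boundary. In particular,
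\[
 \int_{B_\delta(x_k)}u_k\ge c\,\delta^{n-\frac2\alpha}.
\]
Since $n-\frac2\alpha<0$, Lemma \ref{lem_mass} i) provides $R_1$, independent of $k$, such that $B_{R_1\delta}(x_k)$ is unstable. Summing Lemma \ref{lem_mass} ii) we get
\[
 \int_{\Omega\setminus B_{R\delta}(x_k)}u_k\le C(R\delta)^{n-\frac2\alpha}\qquad\text{for }R\ge2R_1 .
\]
Hence $M_k$ is comparable to $\delta^{n-2/\alpha}$, that is, $\delta$ is comparable to $\eps_k$. This proves \eqref{tail}.

Return to the scale $\eps_k$. A subsequence of $(w_k)$ converges locally in $C^1$ to some $w$, defined on $\R^n$ or on a half-space. The positive functions $\eps_k^2\tilde v_k$ have integral $1$, and their gradients tend to zero locally uniformly. So they tend to zero locally uniformly, and $-\Delta w=f_0(w)$. By \eqref{tail}, $\int f_0(w)=1$. In the case of a half-space we reflect $w$ evenly, which doubles this integral. By Lemma \ref{lem_class}, $w$ is radial about its unique maximum point $0$. In the case of a half-space, this point must lie on the plane of reflection.
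\end{proof}

To control the far field we use the standard bounds
\begin{equation}\label{green}
 G>0,\qquad|\nabla G(x,x')|\le C|x-x'|^{1-n},\qquad G(x,x')\le C|x-x'|^{2-n}\ \text{ if }n\ge3 .
\end{equation}
They hold with the same constants for the Green function $G_\eps$ of $-\Delta+\eps^2$ in $\Omega_\eps$.

\begin{lem}\label{lem_far}
Let $\eps_k\to0$, and let $v_k$ solve the Neumann problem for $-\Delta v_k+\eps_k^2v_k=\varrho_k$ in $\Omega_{\eps_k}$, where
\[
 |\varrho_k|\le C,\qquad\int\varrho_k=1,\qquad\lim_{R\to\infty}\limsup_{k\to\infty}\int_{|y|>R}|\varrho_k|=0 .
\]
If $n=2$, assume also that $\int|y|^\gamma|\varrho_k|\le C$ for some $\gamma>0$. Suppose that there are constants $\lambda_k$ such that $v_k-\lambda_k-w\to0$ uniformly on bounded sets, with $w$ as in Lemma \ref{lem_one}. Then
\[
 \limsup_{k\to\infty}\ \sup_{|y|\ge R}\,(v_k-\lambda_k)\le w(R)\qquad\text{for all }R>0 .
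\]
\end{lem}

\begin{proof}
If $n\ge3$, then \eqref{green} gives $\limsup_k\sup_{|y|\ge R'}|v_k|\to0$ as $R'\to\infty$. Hence $\lambda_k\to-w(\infty)$, and the claim follows because $w$ is strictly decreasing.

If $n=2$, the gradient bound gives $|G_\eps(y,y')-G_\eps(y,0)|\le C+C\big|\ln\frac{|y-y'|}{|y|}\big|$. For $|y|\ge1$ this is at most $C(1+\ln_+|y'|+\ln_+\frac1{|y-y'|})$. Therefore $v_k=G_{\eps_k}(\cdot,0)+O(1)$ in $\{|y|\ge1\}$. By the maximum principle, the maximum of $G_{\eps_k}(\cdot,0)$ over $\{|y|\ge R'\}$ is attained at $|y|=R'$. So $\sup_{|y|\ge R'}(v_k-\lambda_k)\le w(R')+C+o(1)$, with $C$ independent of $R'\ge1$. Since $w(R')\to-\infty$, the claim follows.
\end{proof}

We can now show that an interior aggregate is always unstable with respect to translation.

\begin{lem}\label{lem_boundary}
In Lemma \ref{lem_one}, the case $\dist(x_k,\pO)/\eps_k\to\infty$ does not occur.
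\end{lem}

\begin{proof}
Suppose it does. We work in the original variables and omit $k$. By Lemma \ref{lem_far} and \eqref{f} there is $R$ such that, outside $B_{R\eps}(x_k)$, the functions $u$ and $V$ are negligible and $u/V$ is bounded. Let $\chi$ be a cut-off between $B_{R\eps}(x_k)$ and $B_{2R\eps}(x_k)\Subset\Omega$, and put $\hat u:=\chi u$. Let $\psi\in H^2(\R^n)$ solve $-\Delta\psi+\psi=\hat u$ in all of $\R^n$. The functions $u$, $v$, $\nabla v$ and $\psi$ are bounded by powers of $1/\eps$.

We test \eqref{B} with $(\partial_i\hat u,\partial_i\psi)$, which is allowed since $\io\partial_i\hat u=0$. As $\nabla u=V\nabla v$,
\[
 \io\frac{|\nabla\hat u|^2}V=\io\nabla\hat u\cdot\nabla v+o(1)=\io\hat u(u-v)+o(1).
\]
Furthermore,
\[
 \sum_i\|\partial_i\psi\|^2_{H^1(\Omega)}\le\sum_i\|\partial_i\psi\|^2_{H^1(\R^n)}=\io\nabla\hat u\cdot\nabla\psi=\io\hat u(\hat u-\psi).
\]
Stability therefore implies
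\[
 0\le\sum_i\mathcal B(\partial_i\hat u,\partial_i\psi)\le-\io\hat u(v-\psi)+o(1).
\]
On the other hand, the equations for $v$ and $\psi$ give
\begin{align*}
 0\le\|v-\psi\|_{H^1(\Omega)}^2&=\io uv-2\io u\psi+\io\hat u\psi-\|\psi\|^2_{H^1(\R^n\setminus\bar\Omega)}\\
 &=\io\hat u(v-\psi)-\|\psi\|^2_{H^1(\R^n\setminus\bar\Omega)}+o(1).
\end{align*}
Adding these inequalities shows that $\|\psi\|_{H^1(\R^n\setminus\bar\Omega)}\to0$. But the Bessel kernel is positive, so $\psi\ge cM$ on any fixed ball outside $\Omega$. This is a contradiction.
\end{proof}

\section{Locating the aggregate}\label{s4}

Differentiating a moving spike with respect to its position produces large terms which must cancel. We avoid this by keeping the spike fixed and moving the metric.

Fix $\xi_0\in\pO$, and let $a\mapsto\xi(a)$, for $a\in\R^{n-1}$ with $|a|\le a_0$, parametrize a small piece of $\pO$ with $\xi(0)=\xi_0$. Choose an orthonormal frame of $T\pO$ along it. Let $\Xi_a$ be the corresponding Fermi chart at $\xi(a)$, consisting of normal coordinates in $\pO$ and the distance to $\pO$. Cutting off $\Xi_a\circ\Xi_0^{-1}$, we obtain a smooth family of diffeomorphisms $\Psi_a$ of $\bar\Omega$ with $\Psi_0=\mathrm{id}$ and $\Psi_a\circ\Xi_0=\Xi_a$ on a fixed half-ball.

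Pulling back the Euclidean metric by $\Psi_a$ and dilating about $\xi_0$ gives metrics $g_a$ on $\Omega_\eps$, with volume measures $\mu_a$. We use the coordinates $y\in\R^n_+$ given by $x=\Xi_0(\eps y)$ for $|y|<r_0/\eps$. Outside this chart, $|y|$ stands for the distance from the origin. In the chart,
\begin{equation}\label{metric}
 g_a^{ij}\sqrt{g_a}=\delta_{ij}+\eps y_n\big(2\kappa_{ij}-\delta_{ij}\operatorname{tr}\kappa\big)+O(\eps^2|y|^2),\qquad
 \sqrt{g_a}=1-\eps y_n\operatorname{tr}\kappa+O(\eps^2|y|^2),
\end{equation}
where $\kappa=\kappa(a)$ is the second fundamental form at $\xi(a)$, and $\kappa_{in}=\kappa_{ni}=0$. These expansions may be differentiated in $a$. In particular, all $a$-derivatives of $g_a$ are $O(\eps|y|)$ throughout $\Omega_\eps$.

On $\HH:=H^1(\Omega_\eps)$ we use the uniformly equivalent norms $\|\psi\|_a^2:=\int(|\nabla\psi|_{g_a}^2+\eps^2\psi^2)d\mu_a$, and usually omit the index. Let $\bar\psi$ be the mean of $\psi$ over the unit half-ball. Then
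\begin{equation}\label{sob}
 \|\psi\|_{L^{2n/(n-2)}}\le C\|\psi\|\ \text{ if }n\ge3,\qquad\|\psi-\bar\psi\|_{L^4(|y|<R)}\le CR\|\psi\|\ \text{ if }n=2,\ R\ge1 .
\end{equation}
Dropping tildes, we define the $C^2$ functional
\[
 I(a,v):=\frac12\|v\|_a^2-\min_{\lambda\in\R}\Big\{\int F_\eps(v-\lambda)\,d\mu_a+\lambda\Big\}.
\]
We always write $w=v-\lambda$ with the minimizing $\lambda$, which is determined by $\int f_\eps(w)d\mu_a=1$. By \eqref{scaled}, the critical points of $I(a,\cdot)$ are exactly the rescaled and pulled back steady states of mass $M$. At such a point, $I_{vv}$ corresponds to a positive multiple of $Q$.

Translations are removed by restricting to
\[
 \HH_0:=\Big\{\psi\in\HH:\ \int\psi\,\partial_iU\,dy=0\ \text{ for }i=1,\dots,n-1\Big\}.
\]
Note that for $i,l<n$, the integrals of $\partial_iU$ and $W\partial_iU$ over $\R^n_+$ vanish, and $\int_{\R^n_+}\partial_lW\partial_iU=c\,\delta_{il}$ with $c>0$.

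As an approximate solution we take the function $v_a^0\in\HH$ with $\langle v_a^0,\psi\rangle_a=\int U\psi\,dy$ for all $\psi$. By \eqref{green} and Liouville's theorem there are constants $c_\eps$ with $v_a^0-c_\eps\to W$ locally in $C^1$. If $n\ge3$, then $0<v_a^0\le C(1+|y|)^{2-n}$, and we may take $c_\eps=-W(\infty)$. If $n=2$, the expansion defining $\Lambda$ gives $v_a^0-c_\eps\le C-\frac1\pi\ln|y|$ for $|y|\ge1$.

\begin{lem}\label{lem_coercive}
Consider any sequence $(\eps,a,v)$ with $\eps\to0$, $|a|\le a_0$ and $\|v-v_a^0\|\to0$.
\begin{itemize}
\item[i)] We have $w\to W$ in $H^1_{loc}$. There are $R,c>0$ such that $E:=\{|y|>R,\ w>-c\}$ satisfies
\begin{equation}\label{E}
 \int_E(1+w_+)^{\frac{2n}{n-2}}\to0\ \text{ if }n\ge3,\qquad\int_E|y|^Ne^w\to0\ \text{ for every $N$ if }n=2 .
\end{equation}
\item[ii)] We have $\|I_v(a,v)\|\to0$.
\item[iii)] There is $c>0$ such that eventually $I_{vv}(a,v)[\psi,\psi]\ge c\|\psi\|^2$ for all $\psi\in\HH_0$.
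\end{itemize}
\end{lem}

\begin{proof}
i) Let $d:=v-v_a^0$. Put $\hat w:=v-c_\eps$ if $n\ge3$, and $\hat w:=v-c_\eps-\bar d$ if $n=2$. Then $\hat w\to W$ in $H^1_{loc}$. We first prove \eqref{E} for $\hat w$.

If $n\ge3$, take $c:=|W(\infty)|/3$ and $R$ so large that $v_a^0\le c$ for $|y|>R$. Then $d\ge c$ and $\hat w\le d$ on $E$, and \eqref{sob} applies.

If $n=2$, take $c:=1$ and extend $d$ to $\R^2$ with $\|\nabla d\|_{L^2}\le\delta\to0$. Its mean $d_\rho$ over $B_{2\rho}$ satisfies $|d_\rho-\bar d|\le C\delta\ln\rho$ for $\rho\ge2$. Hence for large $R$ and $\rho\ge R$,
\[
 \hat w+1\le-\frac1{2\pi}\ln\rho+|d-d_\rho|\qquad\text{on }A_\rho:=\{\rho\le|y|\le2\rho\}.
\]
The John-Nirenberg inequality gives $\int_{A_\rho}e^{L(\hat w+1)}\le C\rho^{2-L/(2\pi)}$ with $L:=1/(C\delta)\to\infty$. Summation over dyadic $\rho\ge R$ yields \eqref{E}.

In both cases it follows that $\int f_\eps(\hat w+t)d\mu_a\to\int_{\R^n_+}f_0(W+t)$ for small $|t|$. The limit is strictly increasing in $t$ and equals $1$ at $t=0$. So the constant $w-\hat w$ tends to zero, and i) holds after halving $c$.

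ii) By \eqref{E}, \eqref{sob} and the negligibility of $f_\eps$ and $f_\eps'$ on $(-\infty,-c]$,
\begin{equation}\label{tails}
 \sup_{\|\psi\|\le1}\int_{|y|>R}\Big(f_\eps(w)\big(1+|\psi-\bar\psi|\big)+f_\eps'(w)\big(1+|\psi-\bar\psi|^2\big)\Big)d\mu_a\to0 .
\end{equation}
Both $U\,dy$ and $f_\eps(w)d\mu_a$ have mass one, so
\[
 I_v[\psi]=\langle d,\psi\rangle_a+\int(\psi-\bar\psi)\big(U\,dy-f_\eps(w)\,d\mu_a\big).
\]
This is $o(\|\psi\|)$ by i) and \eqref{tails}.

iii) Otherwise there are, along a subsequence, $\psi\in\HH_0$ with $\|\psi\|_a=1$ and
\[
 \min_c\int f_\eps'(w)(\psi-c)^2d\mu_a\ge1-o(1).
\]
Let $\psi_\infty$ be a weak limit of $\psi-\bar\psi$ in $H^1_{loc}$. Local compactness and \eqref{tails} give
\[
 \min_c\int_{\R^n_+}V_0(\psi_\infty-c)^2\ge1\ge\int_{\R^n_+}|\nabla\psi_\infty|^2 .
\]
By Lemma \ref{lem_nondeg}, applied to the even reflection, $\psi_\infty$ lies in the span of $1,\partial_1W,\dots,\partial_{n-1}W$. The constraints defining $\HH_0$ force it to be constant. This contradicts the first inequality.
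\end{proof}

All limits in the rest of this section are taken as $\eps\to0$, uniformly in $|a|\le a_0$.

\begin{lem}\label{lem_reduce}
There is $\delta_0>0$ such that for small $\eps$, the restriction of $I(a,\cdot)$ to $\HH_0$ has exactly one critical point $v_a$ with $\|v_a-v_a^0\|<\delta_0$. The map $a\mapsto v_a$ is $C^1$ into $\HH$ and continuous into $H^2$. We have $\|v_a-v_a^0\|\to0$ and $w_a\to W$ locally in $C^1$. Moreover, $w_a\le-c$ for $|y|\ge2R_*$, and
\begin{equation}\label{decay}
 |\nabla v_a|\le C(1+|y|)^{1-n},\qquad|v_a|\le C(1+|y|)^{2-n}\ \text{ if }n\ge3 .
\end{equation}
\end{lem}

\begin{proof}
Arguing by contradiction with Lemma \ref{lem_coercive} iii), we find $\delta_0,c>0$ such that $I_{vv}\ge c$ on $\HH_0$ whenever $\|v-v_a^0\|\le\delta_0$ and $\eps$ is small. The space $\HH_0$ contains a point at distance $o(1)$ from $v_a^0$, and there $I_v=o(1)$. Uniform convexity gives existence and uniqueness of $v_a$, and $\|v_a-v_a^0\|\to0$. The implicit function theorem gives $C^1$ dependence.

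With Lagrange multipliers $b_i$, which tend to zero by Lemma \ref{lem_coercive} ii), $v_a$ solves the Neumann problem for
\begin{equation}\label{mult}
 -\Delta_{g_a}v_a+\eps^2v_a=\varrho:=f_\eps(w_a)+\frac1{\sqrt{g_a}}\sum_{i<n}b_i\partial_iU .
\end{equation}
Since $H^1\subset L^{2p}$, this gives continuity in $H^2$. It also gives $v_a\ge-C\ln\frac1\eps$, and hence $-\Delta_{g_a}w_a\le C(1+(w_a)_+)^p$. By Lemma \ref{lem_coercive} i), the function $(1+(w_a)_+)^{p-1}$ is bounded in $L^r$ on all unit balls for some $r>\frac n2$. Moser's local estimate yields $w_a\le C$. So $\varrho$ is bounded, and $w_a\to W$ locally in $C^1$. By \eqref{E}, Lemma \ref{lem_far} applies after pushing forward by $\Psi_a$. Thus $w_a\le-c$, and $\varrho$ is negligible, for $|y|\ge2R_*$. Now \eqref{decay} follows from \eqref{green}.
\end{proof}

The reduced energy $j(a):=I(a,v_a)$ is of class $C^2$, with
\begin{equation}\label{jj}
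 j'=I_a,\qquad j''=I_{aa}-\big\langle I_{av},(I_{vv}|_{\HH_0})^{-1}I_{av}\big\rangle .
\end{equation}
It detects the steady states together with their stability.

\begin{lem}\label{lem_corr}
Let $\eps$ be small.
\begin{itemize}
\item[i)] The function $v_a$ represents a steady state if and only if $j'(a)=0$. This steady state is stable if and only if $j''(a)\ge0$, and strictly stable if and only if $j''(a)>0$.
\item[ii)] Consider stable steady states with $M_k\to\infty$ whose maximum points tend to $\xi_0$. For large $k$ they are represented by $v_{a_k}$, with $a_k\to0$.
\end{itemize}
\end{lem}

\begin{proof}
i) Let $P_a$ denote the push-forward by the dilated map $\Psi_a$. Put $J:=I(0,\cdot)$ and $\gamma(a):=P_av_a$, so that $I(a,v)=J(P_av)$ and $j=J\circ\gamma$. By Lemma \ref{lem_reduce}, $\gamma$ is $C^1$ into $\HH$, and
\[
 \partial_i\gamma=P_a\tau_i,\qquad\tau_i:=\partial_{a_i}v_a-\eps^{-1}Y_i(\eps y)\cdot\nabla v_a,\qquad Y_i:=(D\Psi_a)^{-1}\partial_{a_i}\Psi_a .
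\]
The vectors $Y_i(0)$ form a basis of $\{y_n=0\}$, and $\partial_{a_i}v_a\in\HH_0$. Since $\nabla v_a\to\nabla W$ locally, the matrix $(\int\tau_i\,\partial_lU\,dy)_{i,l<n}$ is invertible. Therefore
\begin{equation}\label{split}
 \HH=P_a\HH_0\oplus\operatorname{span}\{\partial_1\gamma,\dots,\partial_{n-1}\gamma\}.
\end{equation}
For all $a$ we have
\[
 J'(\gamma(a))[P_a\psi]=0\quad\text{for }\psi\in\HH_0,\qquad J'(\gamma(a))[\partial_i\gamma(a)]=\partial_ij(a).
\]
This proves the first claim. At a point where $J'(\gamma(a))=0$ we can differentiate both identities, using only continuity in $a$ of the arguments in square brackets. This shows that \eqref{split} is orthogonal for $J''$, and that $J''$ is given by $j''$ on the second summand. On the first summand $J''$ is positive definite.

ii) By Lemmas \ref{lem_one} and \ref{lem_boundary} there are $\hat a_k\to0$ such that $x_k=\xi(\hat a_k)+o(\eps_k)$. Pull back the rescaled steady state with the parameter $a=\hat a_k+\eps_kt$. The resulting $w$ converges locally uniformly in $(y,t)$ to $W(y+\xi'(0)t)$. The map
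\[
 t\mapsto\Big(\int W(y+\xi'(0)t)\,\partial_iU\,dy\Big)_{i<n}
\]
has a nondegenerate zero at $t=0$. By the Brouwer degree there are $t_k\to0$ such that, for $a_k:=\hat a_k+\eps_kt_k$, the pulled back signal $v$ lies in $\HH_0$. Now
\[
 \langle v-v_{a_k}^0,\psi\rangle_{a_k}=\int(\psi-\bar\psi)\big(f_\eps(w)\,d\mu_{a_k}-U\,dy\big)=o(\|\psi\|),
\]
because $f_\eps(w)$ is negligible outside a fixed ball by Lemma \ref{lem_far}. The uniqueness in Lemma \ref{lem_reduce} gives $v=v_{a_k}$.
\end{proof}

It remains to compute $j'$ and $j''$.

\begin{lem}\label{lem_expand}
Let $\omega_\eps:=1$ if $n=2$, $\omega_\eps:=\eps\ln\frac1\eps$ if $n=3$, and $\omega_\eps:=\eps$ if $n\ge4$. There is $c_*>0$ such that
\[
 \omega_\eps^{-1}j'\to-c_*(\Lambda\circ\xi)'\qquad\text{and}\qquad\omega_\eps^{-1}j''\to-c_*(\Lambda\circ\xi)''\qquad\text{uniformly in }|a|\le a_0 .
\]
\end{lem}

\begin{proof}
Let $\partial$ be a derivative of order one or two in $a$, taken at fixed $v=v_a$. Then
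\begin{align}
 \partial I&=\tfrac12\partial\|v\|_a^2-\int F_\eps(w)\,\partial(d\mu_a)+O(\eps^2),\label{Ia}\\
 I_{a_iv}[\psi]&=\partial_{a_i}\langle v,\psi\rangle_a-\int f_\eps(w)(\psi-c_\psi)\,\partial_{a_i}(d\mu_a),\label{Iav}
\end{align}
where $c_\psi$ is the mean of $\psi$ with weight $f_\eps'(w)d\mu_a$. The term $O(\eps^2)$ comes from the variation of $\lambda$. It is a product of two integrals $\int f_\eps(w)\partial_{a_i}(d\mu_a)=O(\eps)$, divided by $\int f_\eps'(w)d\mu_a\ge c$. The last integral in \eqref{Iav} is $O(\eps)\|\psi\|$.

\smallskip\noindent\emph{The case $n\ge3$.} Put
\[
 e_\eps:=\eps^2\int_{\Omega_\eps}(1+|y|)^{4-2n}dy .
\]
This is $O(\eps)$ for $n=3$ and $O(\eps^2\ln\frac1\eps)$ for $n\ge4$, so that $e_\eps=o(\omega_\eps)$. By \eqref{decay} we have $\|I_{av}\|^2\le Ce_\eps$. In \eqref{Ia}, the term containing $\eps^2v^2$, the remainders from \eqref{metric} and the region outside the chart also contribute $O(e_\eps)$. Thus \eqref{jj} gives
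\begin{equation}\label{main}
 \partial j=\eps\int_{|y|<r_0/\eps}y_n\Big(\sum_{i,l<n}(\partial\kappa_{il})\,v_{y_i}v_{y_l}-\partial(\Lambda\circ\xi)\big(\tfrac12|\nabla v|^2-F_\eps(w)\big)\Big)dy+o(\omega_\eps).
\end{equation}

If $n\ge4$, then \eqref{decay} allows dominated convergence. By symmetry the integral tends to
\[
 \partial(\Lambda\circ\xi)\int_{\R^n_+}y_n\mathcal T_{11},\qquad\text{where }\ \mathcal T:=\nabla W\otimes\nabla W-\big(\tfrac12|\nabla W|^2-F_0(W)\big)\mathrm{Id}.
\]
The tensor $\mathcal T$ is divergence free. Testing it with the field $y_1y_ne_1$ shows that
\[
 \int_{\R^n_+}y_n\mathcal T_{11}=-\int_{\R^n_+}y_1\mathcal T_{1n}=-\int_{\R^n_+}\frac{y_1^2y_n}{|y|^2}\,W'(|y|)^2\,dy=:-c_*<0 .
\]

If $n=3$, each dyadic half-annulus contributes $O(1)$ to the integral in \eqref{main}. Let $\rho\to\infty$ with $\eps\rho\to0$. By \eqref{mult} and \eqref{decay}, $\rho v(\rho y)$ converges in $C^1$, locally away from $0$, to the decaying solution of the Neumann problem in $\R^3_+$ with a unit source at $0$. This solution is $\frac1{2\pi|y|}$. Hence the integral in \eqref{main}, divided by $\ln\frac1\eps$, tends to
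\[
 \frac{\partial(\Lambda\circ\xi)}{4\pi^2}\int_{S^2_+}\theta_3\Big(\theta_1^2-\frac12\Big)d\theta=-\frac{\partial(\Lambda\circ\xi)}{16\pi}.
\]

\smallskip\noindent\emph{The case $n=2$.} Here the far field contributes at leading order. We first show that $j'$ and $j''$ converge, and then identify their limits.

In the variable $x$, the space $\HH$ is $H^1(\Omega)$, with a norm independent of $\eps$. By \eqref{mult}, $v_a\to G_a:=G(\Psi_a(\cdot),\xi(a))$ in $C^1$ away from $\xi_0$, and
\[
 |\nabla_xv_a|\le C|x-\xi_0|^{-1},\qquad|v_a|\le C\big(1+\big|\ln|x-\xi_0|\big|\big).
\]
The $a$-derivatives of the metric are $O(|x-\xi_0|)$. By dominated convergence, $I_a$ and $I_{aa}$ converge, and $I_{a_iv}$ converges in $\HH^*$ to some $\ell_i$. The limits are the first terms of \eqref{Ia} and \eqref{Iav} with $G_a$ in place of $v$.

If $\psi$ is constant near $\xi_0$, then $\psi\in\HH_0$ for small $\eps$, and $I_{vv}[\psi,\cdot]-\langle\psi,\cdot\rangle_a$ is negligible. Let $\chi_i$ be the Riesz representative of $\ell_i$. Coercivity on $\HH_0$ gives
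\[
 \big\|(I_{vv}|_{\HH_0})^{-1}I_{a_iv}-\psi\big\|\le C\|\chi_i-\psi\|+o(1).
\]
Such $\psi$ are dense in $H^1(\Omega)$, so $(I_{vv}|_{\HH_0})^{-1}I_{a_iv}\to\chi_i$. All this remains true if $a$ varies along a convergent sequence. By \eqref{jj}, both $j'$ and $j''$ therefore converge uniformly.

Testing \eqref{mult} with $v_a\in\HH_0$ gives $\|v_a\|_a^2=\lambda+\int f_\eps(w_a)w_a\,d\mu_a$. Hence $j=-\frac\lambda2+C_1+o(1)$. Green's representation at $\xi(a)$, together with $\int\varrho\,d\mu_a=1$, gives
\[
 \lambda=v_a(0)-W(0)+o(1)=\frac1\pi\ln\frac1\eps+\Lambda(\xi(a))+C_2+o(1).
\]
The constants $C_1$ and $C_2$ depend only on $W$. So $j$ converges uniformly to $-\frac12\Lambda\circ\xi$, up to additive constants independent of $a$. This identifies the limits of $j'$ and $j''$, with $c_*=\frac12$.
\end{proof}

\section{Proof of the main results}\label{s5}

\begin{proof}[Proof of Theorem \ref{theo1}]
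The assertion on convergence follows from Lemmas \ref{lem_exist} and \ref{lem_generic}.

Take any sequence of stable steady states with $M_k\to\infty$, and let $\xi_k\in\pO$ be a point nearest to the maximum point $x_k$. By Lemmas \ref{lem_one}--\ref{lem_boundary}, along a subsequence the functions $w_k$, rescaled about $\xi_k$, tend to $W$ uniformly on bounded sets and satisfy $w_k\le\frac12W(2R_*)<0$ for $|y|\ge2R_*$. By \eqref{f}, this gives \eqref{spike} for large $k$, with $c$ independent of the sequence.

We may assume $\xi_k\to\xi_0$. By Lemma \ref{lem_corr} there are $a_k\to0$ with $j'(a_k)=0$ and $j''(a_k)\ge0$. Lemma \ref{lem_expand} shows that $\xi_0\in\mathcal K$. Since the sequence was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
i) The set $\mathcal K$ is compact and discrete, hence finite. Apply Section \ref{s4} with $\xi_0=\xi_l$ and $a_0$ small. By Lemma \ref{lem_expand}, for large $M$ we have $j''>0$ on $\{|a|\le a_0\}$, and $j$ has exactly one critical point there, which tends to $0$. By Lemma \ref{lem_corr} i), it yields a strictly stable steady state concentrating at $\xi_l$. By Theorem \ref{theo1} and Lemma \ref{lem_corr} ii), there are no other stable steady states when $M$ is large. Lemma \ref{lem_lin} shows that these $N$ states are exponentially asymptotically stable, so their basins are open. By Lemma \ref{lem_generic}, the complement of the union of the basins is thin, and so has empty interior.

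ii) A stable steady state exists by Lemma \ref{lem_generic}. Fix $\xi_0\in\pO$. By Lemma \ref{lem_corr} ii), every stable steady state of large mass is, after a rotation, represented by some $v_a$. Apply the further rotation that takes the chart $\Xi_a$ to $\Xi_0$. It preserves the constraints and takes the approximate solution at $\xi(a)$ to the one at $\xi_0$. The rotated state is thus the unique critical point from Lemma \ref{lem_reduce} with $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3}]
By Lemma \ref{lem_super} there is no stable steady state of large mass. The claim follows from Lemma \ref{lem_generic}.
\end{proof}

\section{Appendix: A general avoidance result for unstable fixed points}

The following is a version of the classical center-stable manifold argument (cf.\ \cite{Henry}). We include its short proof because the fixed points need not be isolated or hyperbolic, and the map need not be invertible.

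\begin{lem}\label{lem_app}
Let $E$ be a separable Banach space, $O\subset E$ open, and $\Phi\in C^1(O,E)$ such that $\Phi'(x)$ has dense range for all $x\in O$. Let $\Sigma$ be the set of fixed points at which $\Phi'$ is compact and has an eigenvalue of modulus larger than $1$. Then the set of points whose iterates are all defined and converge to a point of $\Sigma$ is thin.
\end{lem}

\begin{proof}
Let $x_*\in\Sigma$ and $L:=\Phi'(x_*)$. Split the spectrum of $L$ along a suitable circle of radius larger than $1$. This gives complementary projections $P_+\neq0$ and $P_-$ commuting with $L$, numbers $1<\rho_-<\rho_+$, and an equivalent norm with $\|z\|=\max\{\|P_+z\|,\|P_-z\|\}$, such that
\[
 \|LP_+z\|\ge\rho_+\|P_+z\|,\qquad\|LP_-z\|\le\rho_-\|P_-z\| .
\]
Let $B$ be an open ball about $x_*$ on which $\|\Phi'-L\|\le\frac13(\rho_+-\rho_-)$. If the difference $d$ of two points of $B$ satisfies $\|P_+d\|>\|P_-d\|$, then so does the difference of their images, and $\|P_+d\|$ is multiplied by at least $\rho_-$. Hence any two orbits that stay in $B$ forever satisfy
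\begin{equation}\label{cone}
 \|P_+d\|\le\|P_-d\| .
\end{equation}

Countably many such balls cover $\Sigma$. It therefore suffices to show, for each of them and each $k$, that $Z:=\{x:\Phi^i(x)\in B\text{ for all }i\ge k\}$ is thin. Let $x\in Z$. The operator $A:=(\Phi^k)'(x)$ has dense range, so there is $e\in E$ with $\|P_+Ae\|>2\|P_-Ae\|$. Let $E'$ be a closed hyperplane complementary to $e$. For $x_1,x_2\in Z$ near $x$, write $x_1-x_2=te+z$ with $z\in E'$. Then
\[
 \Phi^k(x_1)-\Phi^k(x_2)=tAe+Az+o(|t|+\|z\|)\qquad\text{as }x_1,x_2\to x,
\]
and \eqref{cone} yields $|t|\le C\|z\|$. So near $x$ the set $Z$ lies in a Lipschitz graph over $E'$. By separability, countably many such neighborhoods cover $Z$.
\end{proof}

\end{document}
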